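\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\lri}{\mathfrak o}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[The linear arithmetic fundamental lemma]{The linear arithmetic fundamental lemma and the biquadratic fundamental lemma for the unit element}
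\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the linear arithmetic fundamental lemma for the unit element of the Hecke algebra, in every rank and over every non-archimedean local field. We also prove, for the unit element, its biquadratic extension and the biquadratic Guo--Jacquet fundamental lemma, both conjectured by Howard and Li. Starting from their formula for intersection numbers in Lubin--Tate space, the proof is a count of lattices. It combines moments of random $p$-adic matrices with $\delta$-equivalence, a device introduced by Voll for submodule zeta functions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Orbital integrals and intersection numbers for pairs of quadratic fields}
Let $F$ be a non-archimedean local field with valuation ring $\lri$, uniformizer $\pi$, valuation $v$ and residue field $k$ of cardinality $q$. Let $E/F$ be the unramified quadratic extension and $E'/F$ any separable quadratic field extension. Write $\lri_E=\lri[\zeta]$ and $\lri_{E'}=\lri[\zeta']$, where $\zeta'$ is a uniformizer if $E'/F$ is ramified. Let $\D$ be the free product of the $\lri$-algebras $\lri_E$ and $\lri_{E'}$. A $\D$-module is thus an $\lri$-module with an action of each of the two rings. Following \cite{HL}, consider
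\[
w=\zeta\zeta'+\bar\zeta'\bar\zeta,\qquad \delta=\zeta\zeta'-\zeta'\zeta\quad\in\D .
\]
Put $A=\lri[X]$, and let $t\in A$ be the monic quadratic polynomial with roots $\zeta\otimes\zeta'+\bar\zeta\otimes\bar\zeta'$ and $\zeta\otimes\bar\zeta'+\bar\zeta\otimes\zeta'$. If $E'/F$ is unramified, then $B:=A/(t)\cong\lri\times\lri$. Otherwise $t$ is an Eisenstein polynomial and $B$ is a discrete valuation ring.

Since $\theta=\zeta-\bar\zeta$ is a unit, $\zeta'$ is the sum of an $\lri_E$-linear part $\zeta'_+$ and an antilinear part $\zeta'_-$. One finds $w=\theta\zeta'_++(\zeta'+\bar\zeta')\bar\zeta$ and $\delta=\theta\zeta'_-$. Splitting the quadratic equation of $\zeta'$ into its two parts shows that $\D$ is generated over $\lri_E$ by $w$ and $\delta$, subject to
\begin{equation}\label{rel}
w\text{ is central},\qquad \delta\zeta=\bar\zeta\delta,\qquad \delta^2=t(w).
\end{equation}
We regard $\D$ as an $A$-algebra through $X\mapsto w$.

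Given a homomorphism from $\D$ to a central simple $F$-algebra of degree $2n$, the reduced characteristic polynomial of $w$ is the square of a monic polynomial $f$ of degree $n$, called the \emph{invariant}. We call a monic $f\in A$ \emph{regular} if it is separable and prime to $t$ in $F[X]$. For such $f$ set
\[
R=A/(f),\qquad L=R\otimes_\lri F,\qquad m(f)=v(\Res(t,f)).
\]
Let $\Gamma\le L^\times$ be generated by one uniformizer from each field factor of $L$.

By \eqref{rel}, $\D\otimes_AL$ is a quaternion algebra over $L$. If it splits, there is a unique $\D\otimes F$-module $W_f$ of dimension $2n$ with invariant $f$, and its automorphism group is $L^\times$. Otherwise there is none. For irreducible $f$, the algebra splits if and only if $t(w)$ is a norm from $E\otimes L$, that is, if and only if $m(f)$ is even. Define
\[
O^{\D}(f)=\#\bigl(\Gamma\backslash\{\D\text{-lattices in }W_f\}\bigr),
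\]
and $O^\D(f)=0$ if $W_f$ does not exist. A \emph{chain} is a pair $(M,M')$ of $R$-lattices in $L$ with $tM\subseteq M'\subseteq M$. Writing $[M:M']$ for the length of $M/M'$, define
\[
O(f;u)=\sum_{(M,M')\bmod\Gamma}u^{[M:M']}\in\mathbb Z[u].
\]
These are the two orbital integrals of the unit element of the Hecke algebra of $\GL_{2n}(F)$ that are compared in \cite{HL}; see Remark~\ref{rem:norm}. Our first result is the biquadratic fundamental lemma.

\begin{theorem}\label{FL}
For every regular $f$ we have $O^\D(f)=O(f;-1)$.
\end{theorem}

Now let $\mathbb X$ be the one-dimensional formal $\lri$-module of height $2n$ over $\bar k$. Its endomorphism ring is the maximal order $\lri_D$ of a division algebra of degree $2n$. Its deformation space $\mathcal M$, the Lubin--Tate space, is regular of dimension $2n$. Fix a homomorphism $\iota:\D\to\lri_D$ with regular invariant $f$. Then $f$ is irreducible and $m(f)$ is odd, because $\D\otimes_AL$ embeds in a division algebra. The loci $\mathcal Z,\mathcal Z'\subset\mathcal M$ to which the actions of $\lri_E$ and $\lri_{E'}$ lift are regular of dimension $n$. Put
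\[
\Int(\iota)=\operatorname{length}\,\mathcal O_{\mathcal Z\cap\mathcal Z'} .
\]
Our main result is the linear arithmetic fundamental lemma (the case $E'\cong E$) together with its biquadratic extension.

\begin{theorem}\label{AFL}
Let $r_L$ be the residue degree of $L/F$. Then
\[
r_L\cdot\Int(\iota)=\frac{d}{du}\,O(f;u)\Big|_{u=-1}.
\]
\end{theorem}

There is no restriction on $n$, on the characteristic, or on the residue characteristic.

\begin{remark}\label{rem:norm}
The analytic side of the conjectures is attached to a pair of embeddings of $F\times F$ and $B\otimes F$ in $\Mat_{2n}(F)$. For the unit element, the orbital integral is a sum over the lattices stable under both maximal orders. These lattices are the chains; see Section~\ref{ss:res}. Up to a sign and a power of $q^s$, the integral is $O(f;-q^{s})$, or $O(f;-q^{2s})$ in some conventions. Here the maximal compact subgroup of the stabilizer $L^\times$ has volume $1$.

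The factor $r_L$ in Theorem~\ref{AFL} reflects this choice of measure, and it equals $1$ for $n\le2$. It disappears if $L^\times/\pi^{\mathbb Z}$ is given volume $n$. It also disappears if one intersects in the disconnected Rapoport--Zink space and divides by $\Gamma$, which leaves $r_L$ components.
\end{remark}

\subsection{Application: non-basic isogeny classes}
Li and Mihatsch \cite{LM} extend the arithmetic conjecture to $\pi$-divisible modules with an \'etale part. They reduce that extension to the basic case and the fundamental lemma. For the unit element, Theorems~\ref{FL} and~\ref{AFL} supply both inputs of their reduction.

\subsection{Context and related work}
For $E'\cong E$, Theorem~\ref{FL} is due to Guo \cite{Guo}, who deduced it from the base change fundamental lemma. The proof below is local and does not use base change.

The linear arithmetic fundamental lemma was proposed by W.~Zhang and formulated by Q.~Li \cite{Li1}, who verified it for $n=1$ and later for $n=2$ \cite{Li2}. Howard and Li \cite{HL} stated the two biquadratic conjectures and checked them for $n=1$. The case $n=2$ and some special orbits are treated in \cite{Li3}. To our knowledge, Theorem~\ref{AFL}, and Theorem~\ref{FL} for ramified $E'$, were open for $n\geq3$. Our only arithmetic-geometric input is the intersection formula of \cite{Li1,HL}, quoted as Theorem~\ref{int}.

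The organizing idea comes from Voll's work on submodule zeta functions \cite{Voll}. He groups lattices into orbits of an operator $\delta$ adapted to a grading. Each orbit meets the set to be counted in a half-line, so it has a distinguished generator and contributes a geometric series. We apply this device to the operator $\delta$ in \eqref{rel}. Counting generators gives Theorem~\ref{FL}. Summing the geometric series, whose signs now alternate, gives the derivative in Theorem~\ref{AFL}.

The use of surjection moments belongs to the circle of the Cohen--Lenstra heuristics \cite{CL}. See \cite{EVW,SW} for the inversion of moments, and \cite{CY} for random matrices viewed as $\lri[X]$-modules. Yun \cite{Yun} expressed orbital integrals on $\GL_n$ through zeta functions that count lattices over an order. Versions of Lemma~\ref{res} and Corollary~\ref{levi} appear in \cite{HL,LM}; we include proofs.

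\subsection{Notation}
Put $\rho=q^{-1}$ and $|a|=q^{-v(a)}$. We write $(x;\rho)_j=\prod_{i=0}^{j-1}(1-x\rho^i)$ and $(\rho)_j=(\rho;\rho)_j$, with $1/(\rho)_j=0$ for $j<0$. Euler's identities read
\begin{equation}\label{euler}
\frac1{(x;\rho)_\infty}=\sum_{j\ge0}\frac{x^j}{(\rho)_j},\qquad
(x;\rho)_\infty=\sum_{j\ge0}\frac{(-x)^j\rho^{\binom j2}}{(\rho)_j}.
\end{equation}
For a finite $\lri$-module $N$, let $\ell(N)$ be its length and $d(N)=\dim N/\pi N=\dim N[\pi]$. For a finite $B$-module $U$ put
\[
\eps(U)=\sum_{P\le U}(-1)^{\ell(P)},
\]
the sum running over $B$-submodules. Thus $O(f;-1)=\sum_{M\bmod\Gamma}\eps(M/tM)$. We write $\Sur$ for a set of surjective homomorphisms and $\av$ for an average over a finite set.

\section{Proofs of Theorems \ref{FL} and \ref{AFL}}

\subsection{Overview of the proofs}
We use two families of random lattices, with expectations $\E$ taken for Haar probability measures.
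\begin{itemize}
\item Fix an $\lri_E$-structure and an $\lri_{E'}$-structure on $\lri^{2n}$. Conjugating the second by $x\in\GL_{2n}(\lri)$ gives a $\D$-lattice $\Lambda_x$, with invariant $g_x$.
\item A matrix $Z\in\Mat_n(\lri)$ makes $\lri^n$ into an $A$-lattice $\Lambda_Z$. Its invariant $g_Z$ is the characteristic polynomial of $Z$.
\end{itemize}
Almost surely the invariants are regular, and
\[
m(g_x)=\ell(\Lambda_x/\delta\Lambda_x),\qquad m(g_Z)=\ell(\Lambda_Z/t\Lambda_Z).
\]
Set
\[
c_n=\frac{\#\GL_{2n}(k)}{\#\GL_n(\lri_E/\pi)\cdot\#\GL_n(\lri_{E'}/\pi)} .
\]
Define a measure $\mu_n$ and a signed measure $\nu_n$ on the monic polynomials of degree $n$ in $A$ by
\[
\int\Phi\,d\mu_n=c_n\,\E\,\Phi(g_x),\qquad
\int\Phi\,d\nu_n=\frac1{(\rho)_n}\,\E\bigl[\Phi(g_Z)\,\eps(\Lambda_Z/t\Lambda_Z)\bigr].
\]

\begin{theorem}[Li \cite{Li1}; Howard--Li \cite{HL}]\label{int}
If $\iota:\D\to\lri_D$ has regular invariant $f$, then
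\[
\Int(\iota)=\int|\Res(f,g)|^{-1}\,d\mu_n(g).
\]
\end{theorem}

This is the intersection formula of these papers for the unit element. There the invariant polynomial is that of an affine transform of $w$, and a power of the discriminants appears. Passing to $w$ absorbs this power.

We show first that Theorem~\ref{FL} amounts to $\mu_n=\nu_n$ for all $n$. We then expand $|\Res(f,g)|^{-1}$ as a sum over the lattices that contain a fixed one. If we integrate only over those $g$ with $m(g)<m(f)$, just the generators of the $\delta$-classes survive. This proves Theorem~\ref{FL} by induction on $m(f)$. Finally, we evaluate the integral in Theorem~\ref{int} with $\nu_n$ in place of $\mu_n$.

\subsection{Extensions and moments}
Consider finite modules $U,J$ over a finite product of complete discrete valuation rings with finite residue fields. We have $\#\Ext^1(U,J)=\#\Hom(U,J)$. Passing to a submodule of $U$ or a quotient of $J$ is surjective on $\Ext^1$. Write $P_\xi$ for the extension with class $\xi$.

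Let $\sum^*_{P\to U}$ denote the sum over isomorphism classes of finite modules surjecting onto $U$, each term divided by the number of automorphisms of $P$ over $U$. Sorting by the kernel $J$ gives
\begin{equation}\label{star}
\sideset{}{^*}\sum_{P\to U}\varphi(P)=\sum_J\frac1{\#\Aut J}\ \av_{\xi\in\Ext^1(U,J)}\varphi(P_\xi).
\end{equation}
The series $\sum_J1/\#\Aut J$ converges \cite{CL}.

\begin{lemma}\label{eps}
Let $U,J$ be finite $B$-modules.
\begin{enumerate}
\item If $\ell(U)$ is odd, then $\eps(U)=0$.
\item $\av_{\xi\in\Ext^1(U,J)}\eps(P_\xi)=\eps(U)\eps(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $U$ is isomorphic to its Pontryagin dual, $\eps(U)=(-1)^{\ell(U)}\eps(U)$. This proves (1).

Fix $U'\le U$ and $J'\le J$. Submodules of $P_\xi$ with image $U'$ that meet $J$ in $J'$ exist if and only if $\xi$ vanishes in $\Ext^1(U',J/J')$. In that case there are $\#\Hom(U',J/J')$ of them. So on average there is exactly one, which gives (2).
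\end{proof}

\begin{lemma}\label{mom}
For a finite $A$-module $N$,
\[
\E\,\#\Sur_A(\Lambda_Z,N)=(\rho)_n/(\rho)_{n-d(N)}.
\]
For a finite $\D$-module $N$, the moment $\E\,\#\Sur_\D(\Lambda_x,N)$ is at most $1/(\rho)_\infty$ and tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
There are $(\#N)^n(\rho)_n/(\rho)_{n-d(N)}$ surjective $\lri$-linear maps $\phi:\lri^n\to N$. Each satisfies $\phi Z=X\phi$ with probability $(\#N)^{-n}$.

The group $\GL_{2n}(\lri)$ is transitive on $\Sur_\lri(\lri^{2n},N)$. The second moment is therefore zero if this set is empty, and otherwise equals
\[
\frac{\#\Sur_{\lri_E}(\lri_E^n,N)\cdot\#\Sur_{\lri_{E'}}(\lri_{E'}^n,N)}{\#\Sur_\lri(\lri^{2n},N)}=\frac{p_E\,p_{E'}}{p_F}.
\]
Here each $p$ is the probability that a random linear map of the relevant kind is onto. All three tend to $1$, and $p_F\ge(\rho)_\infty$.
\end{proof}

In particular $\nu_n$ has finite total variation: the expected number of submodules of $\Lambda_Z/t\Lambda_Z$ is at most $\sum_J1/\#\Aut J$.

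\subsection{Resultants and densities}\label{ss:res}
Let $\D_0$ be the free product of $\lri\times\lri$ and $B$. A $\D_0$-module is a graded module $\Lambda_+\oplus\Lambda_-$ with an endomorphism $\beta$ satisfying $t(\beta)=0$. Let $\tau$ be the sum of the roots of $t$. Wherever the upper right block $Y$ of $\beta$ is invertible, the equation $t(\beta)=0$ says
\begin{equation}\label{block}
\beta=\begin{pmatrix}Z&Y\\-Y^{-1}t(Z)&\tau-Y^{-1}ZY\end{pmatrix}.
\end{equation}
The invariant is the characteristic polynomial of $Z$. Taking $Z=X$ and $Y=1$ on $L\oplus L$, we see that the $\D_0$-lattices $M\oplus M'$ are precisely the chains.

Over $\lri_E$ the algebras $\D$ and $\D_0$ become isomorphic. One grades by the eigenspaces of $\zeta$ and takes $\beta=\theta\zeta'+(\zeta'+\bar\zeta')\bar\zeta$, where $\theta$ and $\bar\zeta$ now act as scalars. Then $Z$ is the restriction of $w$ to $\Lambda_+$, so the invariants agree.

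\begin{lemma}\label{res}
Let $\Lambda$ and $M_0$ be lattices over the same ring $A$, $\D_0$ or $\D$, with coprime regular invariants $g$ and $f$. Put $W=M_0\otimes F$. Then
\[
|\Res(f,g)|^{-1}=\#\Hom(\Lambda,W/M_0)=\sum_{M\supseteq M_0}\#\Sur(\Lambda,M/M_0).
\]
\end{lemma}

\begin{proof}
The second equality sorts homomorphisms by their images. Let $n=\deg g$ and $n_0=\deg f$. Over $A$, with $\Lambda=\Lambda_Z$, the group $\Hom(\Lambda,W/M_0)$ is the kernel of $\phi\mapsto X\phi-\phi Z$ on $(W/M_0)^n$. This map has determinant $\p m\Res(f,g)$ on $W^n$, which settles this case.

In the other cases let $\lri_1,\lri_2$ be the two factors of the free product. The lattice $\Lambda$ is free of rank $n$ over each, and $M_0$ is free of rank $n_0$ over each. Consider the difference map
\[
\Hom_{\lri_1}(\Lambda,M_0)\oplus\Hom_{\lri_2}(\Lambda,M_0)\longrightarrow\Hom_\lri(\Lambda,M_0)
\]
between free $\lri$-modules of rank $4nn_0$. Its tensor product with $F/\lri$ has kernel $\Hom(\Lambda,W/M_0)$. So this group has order $|\Delta|^{-1}$, where $\Delta$ is the determinant of the map.

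Enlarging $M_0$ by length $i$ enlarges both source and target by length $2ni$. Shrinking $\Lambda$ by length $i$ enlarges both by length $2n_0i$. Hence $|\Delta|$ depends only on $\Lambda\otimes F$ and $W$. Over $\D_0$ we may thus take both chains to have two equal members, and then we are back in the case of $A$. The case of $\D$ follows from that of $\D_0$, as $\Delta$ is unchanged by extending scalars to $\lri_E$.
\end{proof}

\begin{corollary}\label{levi}
If $f=f_1f_2$ is regular, then
\begin{align*}
O^\D(f)&=|\Res(f_1,f_2)|^{-1}\,O^\D(f_1)\,O^\D(f_2),\\
O(f;u)&=|\Res(f_1,f_2)|^{-1}\,O(f_1;u)\,O(f_2;u).
\end{align*}
\end{corollary}

\begin{proof}
A lattice in $W_1\oplus W_2$ is given by its projection $\Lambda_1\subset W_1$, its intersection $\Lambda_2$ with $W_2$, and an element of $\Hom(\Lambda_1,W_2/\Lambda_2)$. For chains, $[M:M']$ is additive in this description. The group $\Gamma=\Gamma_1\times\Gamma_2$ acts freely on the pairs $(\Lambda_1,\Lambda_2)$. Now apply Lemma~\ref{res}.
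\end{proof}

\begin{lemma}\label{dens}
There is a positive function $j$ on the regular polynomials of degree $n$ such that
\[
d\mu_n=j(g)\,O^\D(g)\,dg,\qquad d\nu_n=j(g)\,O(g;-1)\,dg .
\]
\end{lemma}

\begin{proof}
This is a Weyl integration formula; the point is that the two Jacobians agree. For regular $g$, let $T_g$ be the torus of units of $L_g=F[X]/(g)$. Let $\omega_g$ be the invariant top form on $T_g$ such that $dZ/dg=\omega_{\GL_n}/\omega_g$ on the conjugacy class $\GL_n/T_g\subset\Mat_n$. Here, for a smooth unimodular group over $\lri$, the letter $\omega$ denotes a generator of its invariant top forms. Put $j(g)=1/\vol_{\omega_g}(\lri_{L_g}^\times)$.

The $\GL_n(\lri)$-orbits of integral points in the class correspond to $A$-lattices in $L_g$, modulo $L_g^\times=\Gamma\times\lri_{L_g}^\times$. Since $\vol\GL_n(\lri)=(\rho)_n$, the formula for $\nu_n$ follows.

Let $H,H'\le\GL_{2n}$ be the centralizers of the two fixed structures. These are smooth unimodular groups over $\lri$. The integral points of $\mathcal Y=\GL_{2n}/H'$ are the $\lri_{E'}$-structures on $\lri^{2n}$. For the invariant form $\omega_{\mathcal Y}$ we have $c_n=\vol\mathcal Y(\lri)/\vol H(\lri)$. So $\mu_n$ is the image of $|\omega_{\mathcal Y}|/\vol H(\lri)$ under the invariant map.

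Over $\lri_E$, the group $H$ becomes $\GL_n\times\GL_n$. By \eqref{block}, $\mathcal Y$ then contains $\Mat_n\times\GL_n$ as an open subscheme, with coordinates $(Z,Y)$. On it, $\omega_{\mathcal Y}=a\,dZ\wedge\omega_{\GL_n}(Y)$ for an invertible function $a$. By $H$-invariance, $a$ does not depend on $Y$. Hence $a$ is a unit of $\lri_E[\Mat_n]$, that is, $a\in\lri_E^\times$.

The fibre over a regular $g$ lies in this open set, because the product of the two off-diagonal blocks of $\beta$ is $-t(Z)$. It is homogeneous under $H$, with stabilizer $T_g$ acting by polynomials in $w$. On it we get $\omega_{\mathcal Y}/dg=\pm a\,\omega_H/\omega_g$. Its $F$-points form one $H(F)$-orbit if $W_g$ exists, and there are none otherwise. The $H(\lri)$-orbits of integral points correspond to $\D$-lattices in $W_g$ modulo $L_g^\times$. The formula for $\mu_n$ follows as before.
\end{proof}

\subsection{$\delta$-equivalence}
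Let $f$ be regular and irreducible with $m=m(f)>0$. Then $t$ is topologically nilpotent on $L$. Let $\mathcal X$ be one of the following two sets.
\begin{itemize}
\item The $\D$-lattices in $W_f$. Here $\delta$ acts by $M\mapsto\delta M$. We fix one such lattice $M_0$, and call $M$ \emph{positive} if $M\supseteq M_0$.
\item The chains in $L$. Here we put $\delta(M,M')=(M',tM)$, and call $(M,M')$ \emph{positive} if $M'\supseteq R$.
\end{itemize}
In both cases $\delta$ is a bijection of $\mathcal X$ with $\delta^2=t$. We call its orbits \emph{$\delta$-classes}. Each class is a nested sequence indexed by $\mathbb Z$, whose positive members form a half-line $\{\delta^{-j}\mathfrak x\mid j\ge0\}$. As in \cite{Voll}, we call $\mathfrak x$ the \emph{generator} of the class. The generators are characterized by
\begin{equation}\label{gen}
M_0\subseteq M,\ \ M_0\not\subseteq\delta M,\qquad\text{respectively}\qquad R\subseteq M',\ \ R\not\subseteq tM .
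\end{equation}

\begin{lemma}\label{classes}
There are finitely many $\delta$-classes. If a function $\varphi$ on $\mathcal X$ is invariant under $\delta$ and $\Gamma$, then
\[
\sum_{\mathcal X/\delta}\varphi=\frac m{2r_L}\sum_{\mathcal X/\Gamma}\varphi .
\]
\end{lemma}

\begin{proof}
Since $L$ is a field, only finitely many members of $\mathcal X$ have a given volume of $M$. Multiplication by $t$ shifts the logarithmic volume $m/r_L$ times as far as a uniformizer of $L$ does. Using intervals of volumes as fundamental domains, we get $\sum_{\mathcal X/t}\varphi=(m/r_L)\sum_{\mathcal X/\Gamma}\varphi$. Each $\delta$-class consists of two $t$-orbits.
\end{proof}

\subsection{Proof of Theorem~\ref{FL}}
In this subsection $(\mathcal R,\eta,\Lambda)$ is either $(\D,\delta,\Lambda_x)$ or $(A,t,\Lambda_Z)$, and a bar denotes reduction modulo $\eta$. The ring $\bar{\mathcal R}$ is $\lri_E\otimes B$ or $B$. It is thus a discrete valuation ring or a product of two.

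\begin{lemma}\label{limit}
There is a constant $C_0>0$ with the following property. For every finite $\mathcal R$-module $N$ and every finitely supported function $\varphi$ on isomorphism classes of finite $\bar{\mathcal R}$-modules,
\[
\lim_{n\to\infty}\E\bigl[\varphi(\bar\Lambda)\,\#\Sur(\Lambda,N)\bigr]=C_0\sideset{}{^*}\sum_{P\to\bar N}\varphi(P).
\]
\end{lemma}

\begin{proof}
Fix $P\twoheadrightarrow\bar N$. Consider the pairs of surjections $\Lambda\to N$ and $\bar\Lambda\to P$ that agree on $\bar N$. Let $\sigma_n(P)$ be their expected number. Every common quotient of $N$ and $P$ is killed by $\eta$, so such pairs are the same as surjections $\Lambda\to N\times_{\bar N}P$. By Lemma~\ref{mom}, $\sigma_n(P)$ is bounded uniformly in $n$ and $P$, and tends to $1$.

We need the expected number of pairs in which $\bar\Lambda\to P$ is an isomorphism. Let $\mathrm{mb}$ be the M\"obius function of finite $\bar{\mathcal R}$-modules. It vanishes on modules that are not semisimple and is multiplicative over the maximal ideals. On a vector space of dimension $r$ over a residue field $\mathbb F_Q$ it equals $(-1)^rQ^{\binom r2}$. For every finite module $K$ we have $\sum_{K'\le K}\mathrm{mb}(K/K')=1$ if $K=0$, and $0$ otherwise. Apply this to $K=\ker(\bar\Lambda\to P)$. By \eqref{star}, the number we need is
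\[
\sum_J\frac{\mathrm{mb}(J)}{\#\Aut J}\ \av_{\xi\in\Ext^1(P,J)}\sigma_n(P_\xi).
\]
As $\sum_rQ^{\binom r2}/\#\GL_r(\mathbb F_Q)<\infty$, this tends to $C_0=\sum_J\mathrm{mb}(J)/\#\Aut J$. By \eqref{euler}, $C_0$ is the product of the numbers $(Q^{-1};Q^{-1})_\infty$ over the residue fields, so it is positive. Multiply by $\varphi(P)$, divide by the number of automorphisms of $P$ over $\bar N$, and sum.
\end{proof}

Combine this with \eqref{star} and Lemma~\ref{eps}(2). We obtain power series $C(y)$ and $C'(y)$, independent of $N$ and with nonzero constant terms, such that coefficientwise
\begin{align}
c_n\,\E\bigl[y^{m(g_x)}\,\#\Sur_\D(\Lambda_x,N)\bigr]&\longrightarrow C(y)\,y^{\ell(\bar N)},\label{l1}\\
\frac1{(\rho)_n}\,\E\bigl[y^{m(g_Z)}\eps(\bar\Lambda_Z)\,\#\Sur_A(\Lambda_Z,N)\bigr]&\longrightarrow C'(y)\,y^{\ell(\bar N)}\eps(\bar N).\label{l2}
\end{align}
We have used that $c_n$ and $(\rho)_n$ have positive limits.

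\begin{proof}[Proof of Theorem~\ref{FL}]
We argue by induction on $m=m(f)$, for all degrees at once. By Corollary~\ref{levi} we may assume that $f$ is irreducible. If $m$ is odd, then $W_f$ does not exist, and $O(f;-1)=0$ by Lemma~\ref{eps}(1).

If $m=0$, then $t$ is a unit of $R$. Hence $t=a\bar a$ for a unit $a$ of $R\otimes\lri_E$, and $a^{-1}\delta$ is an antilinear involution of $W_f$. Galois descent identifies the $\D$-lattices in $W_f$ with the $R$-lattices in $L$. Every chain has $M'=M$, so the two sides agree.

Let $m>0$ be even. By the induction hypothesis and Lemma~\ref{dens}, $\mu_n=\nu_n$ on the set $\{g\mid m(g)<m\}$, for every $n$. Taking $N=0$ in \eqref{l1} and \eqref{l2} gives $C(y)\equiv C'(y)\bmod y^m$.

Now integrate $y^{m(g)}|\Res(f,g)|^{-1}$ over this set, against each of the two measures. Expand by Lemma~\ref{res}, using the base lattice $M_0\subset W_f$ for $\mu_n$ and $R\subset L$ for $\nu_n$. The resulting modules $N$ have
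\[
\bar N=M/(M_0+\delta M),\qquad\text{respectively}\qquad\bar N=M/(R+tM).
\]
If $\Lambda$ surjects onto $N$, then $\ell(\bar N)\le m(g)<m$. On the other hand $M/\delta M$, respectively $M/tM$, has length $m$. So only those $M$ with $M_0\not\subseteq\delta M$, respectively $R\not\subseteq tM$, contribute, and they are finite in number. Let $n\to\infty$, apply \eqref{l1} and \eqref{l2}, and cancel $C(y)$. We get
\[
\sum_{\substack{M\supseteq M_0\\ \delta M\not\supseteq M_0}}y^{\ell(\bar N)}\equiv
\sum_{\substack{M\supseteq R\\ tM\not\supseteq R}}y^{\ell(\bar N)}\,\eps\bigl(M/(R+tM)\bigr)\pmod{y^m}.
\]
Both sides are polynomials of degree less than $m$. Hence they are equal, and we may put $y=1$.

By \eqref{gen}, the left-hand side becomes the number of $\delta$-classes of $\D$-lattices. Since $m$ is even,
\[
\eps\bigl(M/(R+tM)\bigr)=\sum_{R+tM\subseteq M'\subseteq M}(-1)^{[M':R+tM]}=\sum_{R+tM\subseteq M'\subseteq M}(-1)^{[M:M']},
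\]
the second equality holding because $\eps(U)=(-1)^{\ell(U)}\eps(U)$ for every $U$. So the right-hand side becomes the sum of $(-1)^{[M:M']}$ over the generators of the $\delta$-classes of chains. This sign is $\delta$-invariant, as $[M:M']+[M':tM]=m$. Lemma~\ref{classes} now gives $O^\D(f)=O(f;-1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{AFL}}
Let $f$ be regular and irreducible of degree $n$, with $m=m(f)$ odd. By Theorem~\ref{int}, Theorem~\ref{FL} and Lemma~\ref{dens}, we have $\Int(\iota)=I$, where
\[
I:=\int|\Res(f,g)|^{-1}\,d\nu_n(g).
\]
We shall write $I$ as a weighted sum over positive chains, remove the weights, and sum over $\delta$-classes. Since $m>0$ and $f$ is irreducible, $f\equiv(X-a)^n\bmod\pi$ for a root $a\in k$ of $t\bmod\pi$. Let $e\in\{1,2\}$ be the multiplicity of this root.

\subsubsection{The weights}
For a finite $B$-module $S$ define the power series
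\[
\kappa_S(x)=\sum_J\frac{(-1)^{\ell(J)}}{\#\Aut J}\ \av_{\xi\in\Ext^1(S,J)}x^{d(P_\xi)},
\]
where $J$ runs over the finite $B$-modules. For $0\le s\le e$ let $S_s=k[X]/(X-a)^s$. Let $\Omega(c,s)$ be the coefficient of $x^c$ in $\kappa_{S_s}(x)/(x;\rho)_\infty$.

Let $(M,M')$ be a positive chain. The module $K=(\pi^{-1}R+M')/M'$ is a quotient of $R/\pi R$, so it is uniserial. Put
\[
c(M')=\ell(K)=n-d(M'/R),\qquad s(M,M')=\ell\bigl(K\cap M/M'\bigr).
\]
As $t$ kills $M/M'$, we have $s(M,M')\le\min(e,c(M'))$.

\begin{lemma}\label{weights}
We have
\[
I=\sum_{M\supseteq R}\ \sum_{R+tM\subseteq M'\subseteq M}(-1)^{[M:M']}\,\Omega\bigl(c(M'),s(M,M')\bigr),
\]
and the inner sum vanishes for all but finitely many $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{eps}(1), $\eps(\Lambda_Z/t\Lambda_Z)=0$ when $m(g_Z)$ is odd, and in particular when $g_Z$ is near $f$. Among monic polynomials of degree $n$, the resultant $\Res(f,g)$ vanishes only at $g=f$. So $|\Res(f,g_Z)|^{-1}$ is bounded where the integrand is nonzero. By Lemma~\ref{res}, $I$ is then a finite sum over $M\supseteq R$ of the terms
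\[
\frac1{(\rho)_n}\,\E\bigl[\eps(\Lambda_Z/t\Lambda_Z)\,\#\Sur_A(\Lambda_Z,N)\bigr],\qquad N=M/R .
\]

Such a term counts pairs $(\phi,\Lambda')$, with sign $(-1)^{[\Lambda_Z:\Lambda']}$. Here $\phi:\Lambda_Z\to N$ is a surjection and $\Lambda'$ is an $A$-submodule of $\Lambda_Z$ containing $t\Lambda_Z$. Sort the pairs by $N'=\phi(\Lambda')=M'/R$, and put $U=N/N'=M/M'$. The $B$-module $P=\Lambda_Z/\Lambda'$ surjects onto $U$. The pairs with given $P\to U$ correspond to the surjections $\Lambda_Z\to N\times_UP$, modulo the free action of the automorphisms of $P$ over $U$. By Lemma~\ref{mom}, the contribution of $M'$ is the absolutely convergent sum
\begin{equation}\label{contr}
\sideset{}{^*}\sum_{P\to U}\frac{(-1)^{\ell(P)}}{(\rho)_{n-d(N\times_UP)}} .
\end{equation}

The image of $N[\pi]=(M\cap\pi^{-1}R)/R$ in $U$ is $S=K\cap U\cong S_{s(M,M')}$. Let $P_S$ be the preimage of $S$ in $P$. The projection $(N\times_UP)[\pi]\to P$ has kernel $N'[\pi]$ and image $P_S[\pi]$. Therefore
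\[
n-d(N\times_UP)=c(M')-d(P_S).
\]
Now use \eqref{star}, the surjectivity of $\Ext^1(U,J)\to\Ext^1(S,J)$, and the first identity in \eqref{euler}. They show that \eqref{contr} equals $(-1)^{\ell(U)}\Omega(c(M'),s(M,M'))$.
\end{proof}

\begin{lemma}\label{key}
We have $\Omega(0,0)=1$, and $\Omega(c,1)=\Omega(c,0)$ for all $c\geq1$.
\end{lemma}

\begin{proof}
The first claim holds because $\kappa_{S_0}(0)=1$. For the second it suffices to prove
\begin{equation}\label{kap}
\kappa_{S_0}(x)-\kappa_{S_1}(x)=(x;\rho)_\infty .
\end{equation}

Let $\mathfrak p$ be the maximal ideal of $B$ that annihilates $S_1$. Then $\pi$ generates $\mathfrak p^e$ locally at $\mathfrak p$. Put $b(J)=\dim\mathfrak p^{e-1}J/\mathfrak p^eJ$. For $\xi\in\Ext^1(S_1,J)\cong J/\mathfrak pJ$, a generator of $S_1$ lifts to $P_\xi[\pi]$ if and only if $\xi$ lies in the kernel of the surjection $J/\mathfrak pJ\to\mathfrak p^{e-1}J/\mathfrak p^eJ$. This happens with probability $\rho^{b(J)}$. In that case $d(P_\xi)=d(J)+1$, and otherwise $d(P_\xi)=d(J)$. Hence the left-hand side of \eqref{kap} is $(1-x)\Sigma$, where
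\[
\Sigma=\sum_J\frac{(-1)^{\ell(J)}\rho^{b(J)}x^{d(J)}}{\#\Aut J}.
\]
We must show that $\Sigma=(\rho x;\rho)_\infty$.

We use two standard facts about finite modules over a discrete valuation ring with maximal ideal $\mathfrak p$ and residue field $k$; see \cite{CL} and \cite[II.(1.6)]{Mac}. Write $\operatorname{rk}J=\dim J/\mathfrak pJ$. First,
\[
\sum_{\operatorname{rk}J=b}\frac{u^{\ell(J)}}{\#\Aut J}=\frac{u^b\rho^{b^2}}{(\rho)_b\,(u\rho;\rho)_b}\qquad(|u|\le1).
\]
At $u=-1$ this is $(-1)^b\rho^{b^2}/(\rho^2;\rho^2)_b$. Second, if $\operatorname{rk}J=i$ and $\operatorname{rk}\mathfrak pJ=b$, then $\#\Aut J=q^{i^2}(\rho)_{i-b}\,\#\Aut(\mathfrak pJ)$.

If $B=\lri\times\lri$, the sum factors over the two components. By \eqref{euler},
\[
\Sigma=\sum_{i\ge0}\frac{(-x)^i\rho^{i^2}}{(\rho^2;\rho^2)_i}\sum_{b\ge0}\frac{(-x)^b\rho^{b^2+b}}{(\rho^2;\rho^2)_b}
=(\rho x;\rho^2)_\infty(\rho^2x;\rho^2)_\infty=(\rho x;\rho)_\infty .
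\]

If $B$ is ramified, then $d(J)=i+b$ and
\[
\Sigma=\sum_{i\ge b\ge0}\frac{(-x)^{i+b}\rho^{i^2+b^2+b}}{(\rho)_{i-b}(\rho^2;\rho^2)_b}
=\sum_{h\ge0}(-x)^h\rho^{\binom{h+1}2}\sum_{j+2b=h}\frac{\rho^{\binom j2}}{(\rho)_j(\rho^2;\rho^2)_b}.
\]
The inner sum is the coefficient of $y^h$ in $(-y;\rho)_\infty/(y^2;\rho^2)_\infty=1/(y;\rho)_\infty$. It therefore equals $1/(\rho)_h$, and again $\Sigma=(\rho x;\rho)_\infty$.
\end{proof}

\subsubsection{Removing the weights}
For $0<T<1$ define the absolutely convergent sums over all positive chains
\[
\Xi(T)=\sum(-1)^{[M:M']}\,T^{[M:R]},\qquad \Xi'(T)=\sum(-1)^{[M:M']}\,T^{[M':R]}.
\]
For fixed $M'$, the quotients $M/M'$ run over the submodules of the $B$-module $V=t^{-1}M'/M'$, which has odd length $m$. So Lemma~\ref{eps}(1) gives
\begin{equation}\label{zero}
\Xi'(T)=0 .
\end{equation}

\begin{proposition}\label{abel}
$I=\lim_{T\to1^-}\Xi(T)$.
\end{proposition}

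\begin{proof}
The outer sum in Lemma~\ref{weights} is finite. We may therefore insert $T^{[M:R]}$ and let $T\to1$. All but finitely many lattices $M'\supseteq R$ contain $\pi^{-1}R$, and for these the weight is $\Omega(0,0)=1$. Thus $I-\lim\Xi(T)$ is the finite sum
\[
\sum_{c(M')\geq1}\ \sum_{M'\subseteq M\subseteq t^{-1}M'}(-1)^{[M:M']}\Bigl(\Omega\bigl(c(M'),s(M,M')\bigr)-1\Bigr).
\]

Fix $M'$ and put $c=c(M')$. By Lemma~\ref{key}, the weight is $\Omega(c,0)$ unless $s(M,M')=2$. That can occur only if $e=2$ and $c\ge2$. It then occurs exactly when $M/M'$ contains the unique submodule $K_2\le K$ of length $2$, and $K_2\le V$. So the inner sum is
\[
\bigl(\Omega(c,0)-1\bigr)\,\eps(V)+\bigl(\Omega(c,2)-\Omega(c,0)\bigr)\,\eps(V/K_2),
\]
with the second term present only in that case. Both $V$ and $V/K_2$ have odd length, so the inner sum vanishes.
\end{proof}

\subsubsection{Summation over $\delta$-classes}
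Let $(M,M')$ be the generator of a $\delta$-class, and put $i=[M:M']$. The positive members of the class are
\[
(M,M'),\quad(t^{-1}M',M),\quad(t^{-1}M,t^{-1}M'),\quad\dots
\]
Their indices are $i,\,m-i,\,i,\dots$, so their signs alternate. The class contributes to $\Xi(T)$ and $\Xi'(T)$ the geometric series
\[
(-1)^i\,T^{[M:R]}\,\frac{1-T^{m-i}}{1-T^m}\qquad\text{and}\qquad(-1)^i\,T^{[M':R]}\,\frac{1-T^{i}}{1-T^m}.
\]
As $T\to1$, these tend to $(-1)^i(m-i)/m$ and $(-1)^ii/m$. There are finitely many classes. By Proposition~\ref{abel} and \eqref{zero},
\[
I=\lim_{T\to1^-}\bigl(\Xi(T)-\Xi'(T)\bigr)=\frac1m\sum_{\delta\text{-classes}}(-1)^i(m-2i).
\]
Since $m$ is odd, the summand is unchanged by $i\mapsto m-i$. It is thus a $\delta$-invariant function of the chain, and Lemma~\ref{classes} applies:
\[
I=\frac1{2r_L}\sum_{(M,M')\bmod\Gamma}(-1)^i(m-2i)
=\frac{m}{2r_L}\,O(f;-1)+\frac1{r_L}\,\frac d{du}O(f;u)\Big|_{u=-1}.
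\]
As $O(f;-1)=0$, this proves Theorem~\ref{AFL}.\qed

\section{The unit element vs.\ the full Hecke algebra}
The conjectures in \cite{Li1,HL} are stated for every element of the spherical Hecke algebra, and so is the intersection formula. We have proved them only for the unit element. For other Hecke functions, the lattice stable under $\lri_E$ and the lattice stable under $\lri_{E'}$ no longer coincide. The invariant then need not be integral, and Lemmas~\ref{mom} and~\ref{weights} do not apply as they stand. We make no claim about that case.

\section{Examples}

\begin{example}
Let $f$ be irreducible with $m$ odd, and suppose that $R$ is the maximal order of $L$. Then $r_L=1$ and $O(f;u)=1+u+\dots+u^m$. Hence $\Int(\iota)=(m+1)/2$. For $n=1$ this is the known formula; cf.\ \cite{Li1,HL}.
\end{example}

\begin{example}
Let $E'/F$ be ramified and $n=3$. In both cases below $m=3$. For a $B$-module of length $3$, the sum $\sum_Pu^{\ell(P)}$ over its submodules is $1+au+au^2+u^3$. Here $a=1$, $q+1$ or $\gamma:=q^2+q+1$, according as the module needs one, two or three generators. Its derivative at $u=-1$ is $3-a$.

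(1) Take $f=X^3-\pi^2$, with $F$ not of characteristic $3$. Modulo $\Gamma$, the $R$-lattices are $\lri_L$, for which $M/tM$ needs two generators, and $q$ principal ones. So $\Int(\iota)=(2-q)+2q=q+2$.

(2) Let $f$ be the minimal polynomial of $\pi\alpha$, where $\lri[\alpha]$ is the valuation ring of the unramified cubic extension $L$. Modulo $\Gamma$ there are $\lri_L$, the $2\gamma$ lattices strictly between $\pi\lri_L$ and $\lri_L$, and $q\gamma$ principal lattices. For these, $M/tM$ needs three, two and one generators respectively. The derivative of $O(f;u)$ at $-1$ is
\[
(3-\gamma)+2\gamma(2-q)+2q\gamma=3(\gamma+1).
\]
Here $r_L=3$, so $\Int(\iota)=q^2+q+2$.
\end{example}

\end{document}
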